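\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[K\"ahler--Einstein metrics are decidable]{Existence of a K\"ahler--Einstein metric is decidable}
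\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm which reads the equations of a smooth projective variety, or of a possibly singular Fano variety, and decides whether it carries a K\"ahler--Einstein metric. More generally, K-stability, K-polystability and K-semistability of log Fano pairs are decidable, and the corresponding loci in any algebraic family are computable.
\end{abstract}

\maketitle

\section{Introduction}

We solve the algorithmic form of the Calabi problem for Fano varieties. By the Yau--Tian--Donaldson theorem \cite{CDS,Tia,Ber,Li22,LXZ}, a Fano variety has a K\"ahler--Einstein metric exactly when it is K-polystable. This condition is algebraic, but it involves infinitely many degenerations. Checking it for a given variety remains a basic problem of the subject; see the recent list of open problems \cite[\S2]{XZ26}.

Complete tests are known when the symmetry group is large: for toric varieties \cite{WZ}, torus actions of complexity one \cite{IS}, and spherical varieties \cite{Del}. In other cases one uses estimates, such as those of \cite{AZ}, which may be inconclusive. They have settled, for instance, the general member of each of the 105 families of Fano threefolds \cite{ACC}. The K-semistable locus of a family is known to be open \cite{BLX,Xu20}, but that statement does not supply its equations. Approximating the stability threshold $\delta$ is not enough either. Semistability means $\delta\ge1$, and $\delta$ equals $1$ for every strictly semistable variety and for every K\"ahler--Einstein Fano variety with infinite automorphism group.

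We study the following question.

\medskip
\noindent
{\bf Problem: K\"ahler--Einstein Recognition.}
{\sl Given equations with algebraic coefficients for a log Fano pair, decide whether it has a K\"ahler--Einstein metric. If it has none, produce either a destabilizing divisor or a K-polystable degeneration.}

\medskip

\begin{thm}\label{main}
There is an algorithm which solves the recognition problem, in all dimensions and for all klt singularities. It also decides whether the pair is K-stable, K-polystable, or K-semistable.
\end{thm}

In \S\ref{sec-concl} we go further. We compute $\delta$ to any precision, and exactly when $\delta\le1$. We also compute the K\"ahler--Einstein locus in any family, and extend the decision procedure to all smooth projective varieties. We obtain no bound on the running time, and the algorithms are not meant for practical use.

The plan of the proof is taken from Bonnot, Braverman and Yampolsky \cite{BBY}. They decide whether a branched covering of the sphere is equivalent to a rational map by searching simultaneously for a Thurston obstruction and for the rational map. Thurston's theorem guarantees that one search succeeds. For us that guarantee comes from \cite{LWX,Li22,LXZ}. What has to be supplied is a finite, checkable proof of polystability.

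This takes two steps. The first is an inequality with computable constants between the invariant $S$ and its finite-level version (Theorem~\ref{estimate}). Its closest predecessor is the uniform Fujita approximation of Blum and Jonsson \cite[\S5]{BJ}, from which we borrow the use of multiplier ideals. Rates of convergence for the finite-level thresholds were obtained in \cite{JRT,Pen}, by arguments which use a valuation computing $\delta$. The second step converts the criterion of Li \cite{Li22} into a strict inequality on a slice of the space of valuations (Proposition~\ref{slice}). This makes the borderline case $\delta=1$ accessible to a finite computation.

\section{K-stability}

This section collects the definitions and the known results that we use. A general reference is \cite{Xu25}. All varieties are over $\CC$.

\subsection{Log Fano pairs}
A {\it log Fano pair} $(X,\Delta)$ consists of a normal projective variety of dimension $n\ge1$ and an effective $\QQ$-divisor, such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample. Call an integer $r\ge1$ {\it admissible} if $r\Delta$ is integral, $L=-r(K_X+\Delta)$ is a very ample Cartier divisor, and the ring
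\[
R=\bigoplus_{m\ge0}R_m,\qquad R_m=H^0(X,mL),
\]
is generated in degree one. Every sufficiently divisible $r$ is admissible. We fix one, and put $N_m=\dim R_m$.

All valuations below are quasi-monomial, possibly trivial. A valuation is {\it divisorial} if it is a positive rational multiple of $\ord_E$, for a prime divisor $E$ over $X$. We write $A(v)$ for the log discrepancy of $v$ with respect to $(X,\Delta)$.

A basis $s_1,\dots,s_{N_m}$ of $R_m$ defines the {\it basis divisor}
\[
D=\frac1{mrN_m}\sum_j\dv(s_j).
\]
Let $S_m(v)$ be the maximum of $v(D)$ over all bases. It is attained on any basis {\it compatible} with $v$, that is, one which contains a basis of each subspace $F_v^\lambda R_m=\{s: v(s)\ge\lambda\}$. Put
\[
\vol(L-tv)=\lim_{m\to\infty}\frac{\dim F_v^{mt}R_m}{m^n/n!},\qquad
S(v)=\frac1{r(L^n)}\int_0^\infty\vol(L-tv)\,dt,
\]
and $\beta(v)=A(v)-S(v)$. The {\it stability threshold} and its finite-level versions \cite{FO,BJ} are
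\[
\delta=\inf_v\frac{A(v)}{S(v)},\qquad \delta_m=\inf_v\frac{A(v)}{S_m(v)},
\]
where $v$ runs over the divisorial valuations.

\begin{thm}[\cite{BJ}, Theorem A and \S\S2--3]\label{thm-BJ}
We have $S_m(v)\to S(v)$ and $\delta_m\to\delta$. Moreover:
\begin{enumerate}
\item $0\le v(s)\le(n+1)rS(v)$ for every nonzero $s\in R_1$ and every $v$;
\item for each $\epsilon>0$ there is $m_0$ such that $S_m(v)\le(1+\epsilon)S(v)$ for all $m\ge m_0$ and all $v$.
\end{enumerate}
\end{thm}

The pair is {\it K-semistable} if and only if $\delta\ge1$, and {\it K-stable} if and only if $\delta>1$ \cite{Fuj19,Li17,BJ,LXZ}. If $\delta<1$ it is {\it K-unstable}. {\it K-polystability} lies between stability and semistability, and we use it only through Theorems~\ref{thm-poly} and~\ref{thm-degen} below. The {\it type} of a pair is the list of those among these properties that it has.

\subsection{Torus actions}
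Let $T\subset\Aut(X,\Delta)$ be a torus of dimension $\rho\ge0$, with character lattice $M$ and dual lattice $M^\vee$. It acts on rational functions and on pluricanonical forms. This gives canonical weight decompositions $R_m=\bigoplus_{\alpha\in M}R_{m,\alpha}$. The {\it barycenter} of the action is
\[
\bar\alpha=\lim_{m\to\infty}\frac1{mrN_m}\sum_{\alpha}(\dim R_{m,\alpha})\,\alpha\in M_\RR .
\]
The Futaki character of $T$ vanishes exactly when $\bar\alpha=0$.

A $T$-invariant valuation $v$ can be {\it twisted} by any $\xi\in M^\vee_\RR$. The twist $v_\xi$ is the $T$-invariant valuation such that
\[
v_\xi(f)=v(f)+\langle\alpha,\xi\rangle
\]
for every rational function $f$ of weight $\alpha$. If $v$ is divisorial or trivial and $\xi$ is rational, then $v_\xi$ is divisorial or trivial. For nonzero $s\in R_{m,\alpha}$ one has
\begin{equation}\label{twist}
v_\xi(s)=v(s)+\langle\alpha,\xi\rangle+mr\big(A(v_\xi)-A(v)\big).
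\end{equation}
For these facts see \cite{Li22} or \cite[Chapter 6]{Xu25}.

The subspaces $F_v^\lambda R_m$ are $T$-invariant, so $v$ has a compatible basis of eigenvectors. By (\ref{twist}), it is compatible with $v_\xi$ too. Averaging (\ref{twist}) over this basis and letting $m\to\infty$ gives
\begin{equation}\label{beta}
\beta(v_\xi)=\beta(v)-\langle\bar\alpha,\xi\rangle .
\end{equation}

The next theorem combines \cite[Theorems 1.2 and 1.3]{Li22}, \cite[Theorem 1.6]{LXZ} and \cite{Ber}. On a singular pair, K\"ahler--Einstein metrics are understood in the usual weak sense.

\begin{thm}\label{thm-poly}
For a log Fano pair the following are equivalent:
\begin{enumerate}
\item it has a K\"ahler--Einstein metric;
\item it is K-polystable;
\item there are a torus $T\subset\Aut(X,\Delta)$ with $\bar\alpha=0$ and a number $\eta>0$ such that every $T$-invariant divisorial valuation has a twist $w$ with $A(w)\ge(1+\eta)S(w)$.
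\end{enumerate}
\end{thm}

\subsection{Degenerations}
Embed $X$ by a basis of some $R_m$, and let $\lambda$ be a diagonal one-parameter subgroup. Let $(\cX,\Delta_\cX)\subset\PP^{N_m-1}\times\CC$ be the closure of the family $\lambda(t)\cdot(X,\Delta)$, $t\ne0$. Suppose that the scheme-theoretic fiber $X_0$ over $0$ is a normal variety, and let $\Delta_0$ be the restriction of $\Delta_\cX$ to it.

Then $\cX$ is normal. The relation $-mr(K_\cX+\Delta_\cX)\sim\cO(1)$ holds away from $X_0$, and hence everywhere, since $X_0$ is a prime principal divisor. By adjunction, $-(K_{X_0}+\Delta_0)$ is ample. If $(X_0,\Delta_0)$ is klt, we call it a {\it special degeneration} of $(X,\Delta)$. These are exactly the central fibers of special test configurations, the trivial one included.

\begin{thm}\label{thm-degen}
A log Fano pair is K-semistable if and only if it has a K-polystable special degeneration. This degeneration is unique up to isomorphism.
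\end{thm}

Existence and uniqueness are proved in \cite{LWX}. The ``if'' direction is the openness of K-semistability \cite{BLX,Xu20}, applied to the family $\cX$.

\begin{thm}[\cite{LXZ}, Theorems 1.1, 1.2 and 1.8]\label{thm-opt}
Suppose $\delta<1$. Then $\delta$ is rational, and there is a divisor $E$ over $X$ with $A(E)=\delta S(E)$ whose associated graded ring $\gr_ER$ is finitely generated. Moreover, there is an effective $D\sim_\QQ-(K_X+\Delta)$ such that $(X,\Delta+(1-\delta)D)$ is a K-semistable log Fano pair.
\end{thm}

\subsection*{Three examples}
The blow-up of $\PP^2$ at a point is K-unstable. Its exceptional curve has $A=1$ and
\[
S=\frac18\int_0^2\big(9-(1+t)^2\big)\,dt=\frac76 .
\]

The pair $(\PP^1,\frac12[0]+\frac12[\infty])$ is K-polystable. Here $S=\frac12$ for every point, and $A=\frac12$ at $0$ and $\infty$, so $\delta=1$.

The pair $(\PP^1,\frac12[0]+\frac14[1]+\frac14[\infty])$ also has $\delta=1$. It degenerates to the previous pair when the point $1$ is pushed to $\infty$. It is therefore K-semistable, but has no K\"ahler--Einstein metric.

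\subsection{A finite description of a pair}\label{sec-model}
We describe $X$ by homogeneous equations. We write $\Delta=\sum d_i\Delta_i$ with $d_i\in\QQ$, and describe each $\Delta_i$ as the codimension one cycle of a subscheme of $X$.

It is convenient to allow arbitrary complex coefficients at first, in the manner of \cite{BSS}. A {\it program} is a Turing machine with extra registers that hold complex numbers. It can perform field operations and zero tests on them. It can also {\it choose} an arbitrary complex number, and hence an arbitrary bit or integer. A run may halt with an {\it answer}, which is a finite word, or it may be abandoned, or it may go on forever. We say that the program {\it halts} on an input if some run does.

\begin{lem}\label{simulate}
Fix a program. Let the coefficients of the input be regular functions on an affine variety $B$ defined over $\Qbar$. Let $B(t,w)$ be the set of $b\in B(\CC)$ for which some run of length at most $t$ halts with answer $w$. Then $B(t,w)$ is constructible over $\Qbar$, and an ordinary Turing machine can compute it.
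\end{lem}

\begin{proof}
There are finitely many sequences of outcomes of at most $t$ zero tests. For each of them, the registers hold explicit rational functions of $b$ and of the chosen numbers. The sequence occurs precisely when a finite system of polynomial equations and inequations holds. Now eliminate the chosen numbers.
\end{proof}

Take $B$ to be a point and try $t=1,2,\dots$. This turns a program into an ordinary algorithm on inputs over $\Qbar$, which stops exactly when the program halts. By the Nullstellensatz, the numbers chosen in a halting run can be taken algebraic, so they can be found by enumeration.

We use the standard constructions of computational algebraic geometry \cite{GP,Vas}. They require only field operations, zero tests and factorization, so programs can perform them. They include:
\begin{itemize}
\item images, closures, irreducible components, non-smooth loci, and tests of normality;
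\item initial ideals and multigraded Hilbert series;
\item divisors of rational functions and pluricanonical forms, pullbacks of Cartier divisors, and sections of divisorial sheaves;
\item deciding first-order statements about the field $\CC$.
\end{itemize}
A program finds a log resolution by choosing an ideal, blowing it up, and applying the Jacobian criterion. It can therefore compute log discrepancies and test whether a pair is klt. It finds an admissible $r$ by choosing one and checking that $-r(K_X+\Delta)$ gives a projectively normal embedding. Whenever a check fails, the run is abandoned.

\section{Outline of the proof of Theorem \ref{main}}

We will construct two programs, each taking a log Fano pair $(X,\Delta)$ as input.
\begin{itemize}
\item[$A_1$] halts if and only if the pair is K-unstable. A halting run produces a divisor $E$ over $X$ with $A(E)<S(E)$.
\item[$A_2$] halts if and only if the pair is K-semistable. A halting run produces a K-polystable special degeneration $(X_0,\Delta_0)$, and reports whether it is K-stable.
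\end{itemize}
The second one calls a subroutine, described in the Appendix.
\begin{itemize}
\item[$A_3$] takes a smooth quasi-projective variety $U$, a quasi-projective variety $B$, and a rational combination $\Gamma$ of effective Cartier divisors on $U\times B$, none of which contains a fiber $U\times\{b\}$. It decides whether $(U,\Gamma_b)$ is log canonical for all $b\in B$.
\end{itemize}
Negative coefficients are allowed in $\Gamma$. Log canonicity means, as usual, that all log discrepancies are nonnegative.

\begin{proof}[Proof of Theorem \ref{main}, given $A_1$ and $A_2$]
Simulate both programs in parallel by Lemma~\ref{simulate}. Exactly one of them halts. If $A_1$ does, the pair is K-unstable and we have a destabilizing divisor.

If $A_2$ halts, the pair is K-semistable. By the uniqueness in Theorem~\ref{thm-degen}, it is K-polystable if and only if $(X,\Delta)\cong(X_0,\Delta_0)$. To test this, choose $r$ admissible for both pairs and embed both by $-r(K+\Delta)$. They are isomorphic exactly when an invertible matrix carries one embedded pair to the other. This is a first-order statement, so it can be decided.

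The pair is K-stable if and only if it is K-polystable and $(X_0,\Delta_0)$ is K-stable, and $A_2$ has reported the latter. Finally, Theorem~\ref{thm-poly} settles the existence of the metric.
\end{proof}

\section{Some preliminaries on multiplier ideals}\label{sec-estimate}

Our aim in this section is to bound $S(v)$ from above by $S_p(v)$, with an error which is computable and uniform in $v$.

\medskip
\paragraph{\bf Sections with a prescribed leading term.}
Let $Y$ be a smooth projective variety of dimension $n\ge1$, and let $H$ be very ample. Fix a flag
\[
Y=Y_0\supset Y_1\supset\dots\supset Y_n,
\]
where $Y_i$ is a smooth irreducible hyperplane section of $Y_{i-1}$ for $0<i<n$, and $Y_n$ is a point.

For an effective $\QQ$-divisor $D$, define $\nu(D)\in\QQ^n$ as in \cite[\S1]{LM}. Its first entry is the coefficient $a$ of $Y_1$ in $D$, and the remaining entries are $\nu((D-aY_1)|_{Y_1})$. For a nonzero section $s$ of a line bundle put $\nu(s)=\nu(\dv s)$. On the nonzero elements of a space $V$ of sections, $\nu$ takes exactly $\dim V$ values.

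Let $\cJ(D)$ be the multiplier ideal of $D$ \cite[Chapter 9]{Laz}, and let $A_Y$ be the log discrepancy on $Y$. A section $s$ which vanishes along $\cJ(D)$ satisfies
\begin{equation}\label{mult}
v(s)>v(D)-A_Y(v)\quad\text{for every divisorial }v.
\end{equation}
The following lemma is proved by the lifting argument familiar from the restriction theorem \cite[\S9.5]{Laz}. Vectors are rounded down entry by entry.

\begin{lem}\label{lift}
Let $P$ be a Cartier divisor and $D$ an effective $\QQ$-divisor on $Y$, with $P-D$ nef. Then there is a nonzero section
\[
s\in H^0\big(Y,\cO_Y(K_Y+P+(n+1)H)\otimes\cJ(D)\big)
\]
with $\nu(s)=\fl{\nu(D)}$.
\end{lem}

\begin{proof}
We use induction on $n$. On a curve of genus $g$ we have $\cJ(D)=\cO(-\fl D)$. The divisor $K_Y+P+2H-\fl D$ has degree at least $2g$, so it has a section which does not vanish at the point $Y_1$. This proves the case $n=1$.

Let $n\ge2$, and put $Z=Y_1$. Write $D=aZ+D'$, where $Z$ is not a component of $D'$. Put $a'=a-\fl a$ and $P'=P-\fl aZ$. Then $P'-D'=P-D+a'Z$ is nef. By induction there is
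\[
u\in H^0\big(Z,\cO_Z(K_Z+P'+nH)\otimes\cJ(D'|_Z)\big)
\]
with $\nu(u)=\fl{\nu(D'|_Z)}$.

Let $\mu:Y'\to Y$ be a log resolution of $D'+Z$, and let $Z'$ be the strict transform of $Z$. Put
\[
Q=K_{Y'}+\mu^*(P'+nH)-\fl{\mu^*D'}.
\]
Since $P'+nH-D'$ is ample, $H^1(Y',Q)=0$ by Kawamata--Viehweg vanishing. Thus every section of $(Q+Z')|_{Z'}$ extends to $Y'$.

Rounding down commutes with restriction to $Z'$, because $Z'$ and $\mu^*D'$ have simple normal crossings and no common component. So $u$ is a section of $(Q+Z')|_{Z'}$. Extend it and push the extension forward to $Y$. We obtain a section $u'$ of $K_Y+Z+P'+nH$ with $u'|_Z=u$ and
\[
\mu^*\dv(u')+K_{Y'/Y}\ \ge\ \fl{\mu^*D'}+\mu^*Z-Z'\ \ge\ \fl{\mu^*(D'+a'Z)}.
\]
For the last inequality, note that both sides have coefficient $0$ along $Z'$. Along any other divisor it follows from $a'<1$ and the integrality of $\mu^*Z$.

Hence $u'$ vanishes along $\cJ(D'+a'Z)$. Let $s$ be the product of $u'$ with the $\fl a$-th power of the equation of $Z$. It is a section of $K_Y+P+(n+1)H$ which vanishes along $\cJ(D)$, and $\nu(s)=(\fl a,\nu(u))=\fl{\nu(D)}$.
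\end{proof}

\paragraph{\bf A computable bound for $S$.}
We return to a log Fano pair. Choose a log resolution $\pi:Y\to X$ and write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. Let $d<1$ be the maximum of $0$ and the coefficients of $\Delta_Y$. The reduced support of $\Delta_Y$ is log canonical, so $v(\Delta_Y)\le dA_Y(v)$. Since $A(v)=A_Y(v)-v(\Delta_Y)$, we get
\begin{equation}\label{compare}
A_Y(v)\le \frac{A(v)}{1-d}.
\end{equation}

Choose a very ample $H$ on $Y$. As $\pi^*L$ is big, we can choose $\ell\ge0$ such that $\ell\pi^*L-K_Y-(n+1)H$ has a nonzero section. For $p>\ell$ put
\begin{equation}\label{constants}
a_p=\frac{n!\,p\,N_p}{(p-\ell)^{n+1}(L^n)},\qquad e_p=\frac1{(1-d)\,r\,(p-\ell)}.
\end{equation}
A program can make these choices and compute these rational numbers. As $p\to\infty$ we have $a_p\to1$ and $e_p\to0$.

\begin{thm}\label{estimate}
For every $p>\ell$ and every divisorial valuation $v$,
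\[
S(v)\le a_pS_p(v)+e_pA(v).
\]
\end{thm}

\begin{proof}
Put $m=p-\ell$. For $t\ge0$, let $V_t$ be the space of sections $s$ of $K_Y+m\pi^*L+(n+1)H$ with $v(s)>mt-A_Y(v)$. We claim that
\begin{equation}\label{count}
\dim V_t\ge\frac{m^n}{n!}\vol(L-tv).
\end{equation}

Let $k\ge1$ and $0\ne u\in F_v^{kmt}R_{km}$. Apply Lemma~\ref{lift} to $P=m\pi^*L$ and $D=\frac1k\pi^*\dv(u)$. The resulting section $s$ belongs to $V_t$ by (\ref{mult}), and $\nu(s)=\fl{\nu(u)/k}$. The map $x\mapsto\fl{x/k}$ from $\ZZ^n$ to itself is $k^n$-to-one. Counting values of $\nu$, we find
\[
\dim F_v^{kmt}R_{km}\le k^n\dim V_t .
\]
Letting $k\to\infty$ proves (\ref{count}).

Multiplication by a nonzero section of $\ell\pi^*L-K_Y-(n+1)H$ embeds $V_t$ in $R_p$ and does not decrease $v$. Use a compatible basis of $R_p$ and substitute $\lambda=mt-A_Y(v)$. This gives
\begin{align*}
prN_pS_p(v)&=\int_0^\infty\dim\{s\in R_p: v(s)>\lambda\}\,d\lambda\\
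&\ge\frac{m^{n+1}}{n!}\int_{A_Y(v)/m}^\infty\vol(L-tv)\,dt\\
&\ge\frac{m^{n+1}(L^n)}{n!}\Big(rS(v)-\frac{A_Y(v)}m\Big),
\end{align*}
where the last step uses $\vol(L-tv)\le(L^n)$. Now divide by $rm^{n+1}(L^n)/n!$ and apply (\ref{compare}).
\end{proof}

\section{Algorithm $A_1$: finding a destabilizing divisor}

\paragraph{\bf Lower bounds for $S$.}
Let $E$ be a prime divisor on a smooth projective model of $X$, and write $F^\lambda=F^\lambda_{\ord_E}$. Let $s_1,\dots,s_{N_m}$ be a basis of $R_m$, and give $s_j$ the weight $\ord_E(s_j)$. Denote by $G^\lambda R_{km}$ the span of the monomials of degree $k$ in the $s_j$ which have total weight at least $\lambda$. Put
\[
W(k)=\sum_{\lambda=1}^\infty\dim G^\lambda R_{km},\qquad \sigma=\lim_{k\to\infty}\frac{W(k)}{kmrN_{km}} .
\]

\begin{prop}\label{lower}
The limit $\sigma$ exists, is rational, and can be computed. Moreover:
\begin{enumerate}
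\item $\sigma\le S(E)$;
\item if the bases are compatible with $\ord_E$, then $\sigma\to S(E)$ as $m\to\infty$;
\item if $\gr_ER$ is finitely generated, then $\sigma=S(E)$ for some $m$ and some basis.
\end{enumerate}
\end{prop}

\begin{proof}
The associated graded ring of the filtration $G$ is the quotient of a polynomial ring by the initial ideal of $X$, taken with respect to lowest weight. The number $W(k)$ is the total weight of its part of degree $k$. For large $k$ this is a polynomial in $k$ of degree at most $n+1$, which can be read off the bigraded Hilbert series. This proves the first assertion.

We have $G^\lambda R_{km}\subset F^\lambda R_{km}$. Hence $W(k)\le kmrN_{km}S_{km}(E)$, and (1) follows.

For (2), write
\[
\frac{W(k)}{kmrN_{km}}=\frac1r\int_0^\infty\frac{\dim G^{kmt}R_{km}}{N_{km}}\,dt .
\]
The space $G^{kmt}R_{km}$ contains all products of $k$ elements of $F^{mt}R_m$. If $\vol(L-tE)>0$, the graded linear series $(F^{mt}R_m)_m$ contains an ample series \cite[Lemma 1.6]{BC}. Fujita approximation for such series \cite[Theorem 3.5]{LM} then gives
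\[
\liminf_{m\to\infty}\ \liminf_{k\to\infty}\frac{\dim G^{kmt}R_{km}}{N_{km}}\ge\frac{\vol(L-tE)}{(L^n)} .
\]
Fatou's lemma and (1) finish the proof of (2).

For (3), choose $m$ so that the $m$-th Veronese subring of $\gr_ER$ is generated in degree one, and take a compatible basis. Then $F^\lambda=G^\lambda+F^{\lambda+1}$ in $R_{km}$ for all integers $\lambda\ge0$. By descending induction, $F^\lambda=G^\lambda$.
\end{proof}

When $\sigma>0$, we call $q=A(E)/\sigma$ the {\it ratio} of the data $(E,m,(s_j))$. By (1), every ratio is at least $\delta$. By (2), the infimum of all ratios is $\delta$. We call the data an {\it obstruction} if $q<1$.

\medskip
\paragraph{\bf The program $A_1$.}
\begin{itemize}
\item[(I)] Choose a smooth blow-up of $X$ and a prime divisor $E$ on it. Choose $m$ and a basis of $R_m$.
\item[(II)] Compute $A(E)$ and $\sigma$.
\item[(III)] If $A(E)<\sigma$, answer {\bf K-unstable} and halt. Otherwise abandon the run.
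\end{itemize}
Every divisor over $X$ can be chosen in step (I). So $A_1$ halts exactly when $\delta<1$, and then $A(E)<S(E)$.

\section{Algorithm $A_2$: finding a K\"ahler--Einstein degeneration}

\subsection{A slice for the twisting action}
When $T$ is nontrivial, the criterion of Theorem~\ref{thm-poly} cannot be checked directly from Theorem~\ref{estimate}, because the twist depends on the valuation in an unspecified way. We therefore prescribe the twist in advance.

Let $T\subset\Aut(X,\Delta)$ be a torus of dimension $\rho$. Fix a basis $x_0,x_1,\dots$ of $R_1$ consisting of eigenvectors, with weights $\alpha_0,\alpha_1,\dots$. Since $T$ acts faithfully on $X$, the differences $\alpha_j-\alpha_0$ generate $M$. We number the basis so that $\alpha_1-\alpha_0,\dots,\alpha_\rho-\alpha_0$ is a basis of $M_\RR$.

\begin{defn}
A valuation $v$ is {\it pinned} if $v(x_0)=v(x_1)=\dots=v(x_\rho)$.
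\end{defn}

If $T$ is trivial, every valuation is pinned. In general, a $T$-invariant valuation $v$ has exactly one pinned twist $v_\xi$. It is found by solving
\begin{equation}\label{pin}
\langle\alpha_i-\alpha_0,\xi\rangle=-v(x_i/x_0),\qquad 1\le i\le\rho .
\end{equation}

\begin{prop}\label{slice}
The pair $(X,\Delta)$ is K-polystable if and only if there are a torus $T$ with $\bar\alpha=0$, a basis as above, and a number $\theta\in(0,1)$ such that
\begin{equation}\label{strict}
S(v)\le\theta A(v)\quad\text{for every $T$-invariant pinned divisorial }v.
\end{equation}
\end{prop}

\begin{proof}
Assume (\ref{strict}). If $v$ is $T$-invariant and divisorial, the solution $\xi$ of (\ref{pin}) is rational. So $w=v_\xi$ is divisorial or trivial, and in both cases $A(w)\ge\theta^{-1}S(w)$. By Theorem~\ref{thm-poly} the pair is K-polystable.

Conversely, take $T$ and $\eta$ from Theorem~\ref{thm-poly}, and any basis as above. Let $v$ be $T$-invariant, pinned and divisorial. Choose a twist $w=v_\xi$ with $A(w)\ge(1+\eta)S(w)$. By (\ref{beta}),
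\begin{equation}\label{step1}
\beta(v)=\beta(w)\ge\eta S(w).
\end{equation}

Since $v$ is pinned, $\langle\alpha_i-\alpha_0,\xi\rangle=w(x_i)-w(x_0)$ for $1\le i\le\rho$. By Theorem~\ref{thm-BJ}(1), each of these numbers has absolute value at most $(n+1)rS(w)$. The $\alpha_i-\alpha_0$ form a basis of $M_\RR$, so there is a constant $C$, independent of $v$, with
\[
|\langle\alpha_j,\xi\rangle|\le CrS(w)\quad\text{for all }j.
\]

The sections $x_j$ have no common zero, so $\min_jv(x_j)=\min_jw(x_j)=0$. Apply (\ref{twist}) to each $x_j$ and take minima. We obtain
\[
|A(w)-A(v)|\le CS(w).
\]
Together with (\ref{step1}), this gives
\[
A(v)\le A(w)+CS(w)=\beta(v)+(1+C)S(w)\le C'\beta(v),
\]
where $C'=1+(1+C)/\eta$. Hence $S(v)=A(v)-\beta(v)\le(1-1/C')A(v)$.
\end{proof}

\subsection{Certificates}
Fix the constants (\ref{constants}) for $(X,\Delta)$.

\begin{defn}
A {\it certificate} consists of a torus $T\subset\Aut(X,\Delta)$, a basis of $R_1$ as above, an integer $p>\ell$ and a rational number $c>0$, such that:
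\begin{itemize}
\item[(C1)] $\bar\alpha=0$;
\item[(C2)] $a_p/c+e_p<1$;
\item[(C3)] $A(v)\ge c\,v(D)$ for every pinned divisorial valuation $v$, and every basis divisor $D$ formed from a basis of eigenvectors of $R_p$.
\end{itemize}
\end{defn}

Condition (C3) has a geometric meaning. Let $\pi:Y\to X$ be any log resolution of $(X,\Delta)$ on which $[x_0:\dots:x_\rho]$ is a morphism to $\PP^\rho$. Let $U\subset Y$ be the preimage of the complement of the coordinate hyperplanes.

Locally on $Y$ we can write $x_i=hy_i$, where $y_0,\dots,y_\rho$ have no common zero. Thus $v$ is pinned exactly when $v(y_i)=0$ for all $i$, that is, when its center meets $U$. Consequently, for a given $D$, the inequality in (C3) says that
\begin{equation}\label{lc}
\big(U,(\Delta_Y+c\,\pi^*D)|_U\big)\ \text{ is log canonical.}
\end{equation}

\begin{prop}\label{cert}
A log Fano pair is K-polystable if and only if it has a certificate. A pair with a certificate is K-stable if and only if the torus of that certificate is trivial.
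\end{prop}

\begin{proof}
Suppose a certificate is given, and let $v$ be $T$-invariant, pinned and divisorial. It has a compatible basis of eigenvectors in $R_p$, so (C3) gives $S_p(v)\le A(v)/c$. By Theorem~\ref{estimate}, inequality (\ref{strict}) holds with $\theta=a_p/c+e_p<1$. So the pair is K-polystable.

If $T$ is trivial, then (\ref{strict}) says that $\delta\ge1/\theta>1$. If $T$ is nontrivial, twist the trivial valuation by a nonzero $\xi\in M^\vee$. The result is divisorial and has $\beta=0$ by (\ref{beta}), so $\delta\le1$.

Conversely, let the pair be K-polystable. Take $T$, the basis and $\theta$ from Proposition~\ref{slice}, and a rational $c$ with $1<c<1/\theta$. Condition (C1) holds, and so does (C2) for all large $p$. By Theorem~\ref{thm-BJ}(2), for all large $p$ we also have
\begin{equation}\label{inv}
cS_p(v)\le S(v)/\theta\le A(v)
\end{equation}
for every $T$-invariant pinned divisorial $v$.

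It remains to drop the invariance of $v$. Let $D$ be formed from a basis of eigenvectors of $R_p$. Then $D$ is $T$-invariant. We may therefore test (\ref{lc}) on a $T$-equivariant log resolution of $(X,\Delta+D)$ on which $[x_0:\dots:x_\rho]$ is a morphism.

The divisor $\Delta_Y+c\,\pi^*D$ has simple normal crossing support. Its components are $T$-invariant, because $T$ is connected. A component $E$ which meets $U$ is pinned, and its coefficient is
\[
1-A(E)+c\ord_E(D)\le1-A(E)+cS_p(E)\le1
\]
by (\ref{inv}). This proves (\ref{lc}), and hence (C3).
\end{proof}

\begin{prop}\label{check}
There is a program which halts on a log Fano pair if and only if the pair has a certificate. Each halting run produces one.
\end{prop}

\begin{proof}
Compute the constants (\ref{constants}). Choose $\rho$, a basis $(x_j)$ of $R_1$, and weights $\alpha_j\in\ZZ^\rho$. Check that the differences $\alpha_j-\alpha_0$ generate $\ZZ^\rho$, and that the first $\rho$ of them are independent. Check that the ideals of $X$ and of the components of $\Delta$ are homogeneous for this grading. The weights then define a torus in $\Aut(X,\Delta)$.

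The section $x_0$ is a rational $r$-anticanonical form. Check that its weight as a form is $\alpha_0$. The chosen weights then agree with the canonical ones. Every torus in $\Aut(X,\Delta)$, with every permitted basis, arises from some choice.

For large $m$, the sum of the weights of $R_m$ is a polynomial in $m$, determined by the multigraded Hilbert series of $R$. So we can compute $\bar\alpha$ exactly and check (C1). Now choose $p$ and $c$, and check (C2).

The bases of eigenvectors of $R_p$ are parametrized, up to order, by $B=\prod_\alpha GL(R_{p,\alpha})$. The divisors in (\ref{lc}) are the fibers of a single $\QQ$-divisor $\Gamma$ on $U\times B$. One call to $A_3$ therefore checks (C3).
\end{proof}

\subsection{The program $A_2$}
\begin{itemize}
\item[(I)] Choose $m$, a basis of $R_m$, and a diagonal one-parameter subgroup. Compute the limit $X_0$.
\item[(II)] Check that $X_0$ is a normal variety. Compute $\Delta_0$, and check that $(X_0,\Delta_0)$ is klt.
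\item[(III)] Find a certificate for $(X_0,\Delta_0)$ by Proposition~\ref{check}.
\item[(IV)] Answer {\bf K-semistable}, report whether the torus of the certificate is trivial, and halt.
\end{itemize}
By Proposition~\ref{cert}, this program halts exactly when $(X,\Delta)$ has a K-polystable special degeneration. By Theorem~\ref{thm-degen}, that happens exactly when $(X,\Delta)$ is K-semistable. The report in step (IV) says whether the degeneration is K-stable. This completes the proof of Theorem~\ref{main}.

\section{Concluding remarks}\label{sec-concl}

The same programs solve some related problems. The first is quantitative.

\medskip
\noindent
{\bf Problem (a):} {\sl Compute the stability threshold of a given log Fano pair.}

\begin{thm}\label{delta}
There is an algorithm which, given a log Fano pair over $\Qbar$, computes the rational number $\min\{\delta,1\}$ exactly, and computes $\delta$ to any prescribed precision.
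\end{thm}

\begin{proof}
For the exact value, use a program which does one of two things. It may run $A_2$, and answer $1$ if that halts. Alternatively, it may proceed as follows.
\begin{itemize}
\item[(I)] Find an obstruction, with ratio $q<1$.
\item[(II)] Choose an effective $D\sim_\QQ-(K_X+\Delta)$, and check that the pair $(X,\Delta+(1-q)D)$ is klt.
\item[(III)] Run $A_2$ on this log Fano pair. If it halts, answer $q$.
\end{itemize}
The $S$-invariant of the new pair is $qS$. So if step (III) halts, every divisorial $v$ satisfies
\[
A(v)\ge A(v)-(1-q)v(D)\ge qS(v).
\]
Thus $\delta\ge q$. Every ratio is at least $\delta$, so the answer is correct. If $\delta<1$, some run halts, by Theorem~\ref{thm-opt} and Proposition~\ref{lower}(3).

For approximation, the ratios give upper bounds which come arbitrarily close to $\delta$. The subroutine $A_3$, applied to all bases of $R_p$, tests whether $\delta_p\ge c$. If so, Theorem~\ref{estimate} gives $\delta\ge(a_p/c+e_p)^{-1}$. These lower bounds also come arbitrarily close to $\delta$, since $\delta_p\to\delta$. Search until an upper and a lower bound agree to the required precision.
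\end{proof}

\noindent
{\bf Problem (b):} {\sl Given a family of log Fano pairs, find all of its members which have a K\"ahler--Einstein metric.}

\medskip
Here a {\it family} is given by equations whose coefficients are regular functions on an affine variety $B$ over $\Qbar$. We assume that they define a log Fano pair at every $b\in B(\CC)$.

\begin{thm}\label{family}
There is an algorithm which, given a family, partitions $B$ into finitely many explicit constructible sets on which the type of the pair and the number $\min\{\delta,1\}$ are constant. It outputs their values on each set.
\end{thm}

\begin{proof}
Our programs are correct for arbitrary complex coefficients. Combining them, we get a program which halts at every $b\in B(\CC)$, and whose answer in every halting run is the type together with $\min\{\delta,1\}$.

Let $B_t$ be the union over all answers $w$ of the sets $B(t,w)$ of Lemma~\ref{simulate}. For each $t$ only finitely many $w$ occur. The $B_t$ form an increasing sequence of constructible sets which covers $B(\CC)$.

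An irreducible complex variety is not a countable union of proper closed subvarieties. So for each irreducible closed $Z\subset B$, some $B_t$ contains a dense open subset of $Z$. By Noetherian induction, $B_t=B$ for some $t$. We find such a $t$ by testing $t=1,2,\dots$, and output the nonempty sets $B(t,w)$.
\end{proof}

\begin{cor}
\begin{enumerate}
\item It is decidable whether a smooth projective variety over $\Qbar$ has a K\"ahler--Einstein metric.
\item There is an algorithm which, given $n$, outputs a family over a constructible base whose members are, up to isomorphism and with repetitions, exactly the K\"ahler--Einstein Fano manifolds of dimension $n$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{Kol}, there is a computable $m=m(n)$ such that $\pm mK_X$ is very ample whenever $\pm K_X$ is ample. So the ampleness of $\pm K_X$ is decidable. Numerical triviality of $K_X$ is decidable as well. For $n\ge2$ and $H$ ample, the Hodge index theorem shows that it is equivalent to $K_X\cdot H^{n-1}=K_X^2\cdot H^{n-2}=0$. For $n=1$ it means that $\deg K_X=0$.

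If $K_X$ is ample or numerically trivial, the metric exists by the theorems of Aubin and Yau \cite{Aub,Yau}. If $-K_X$ is ample, apply Theorem~\ref{main}. In all other cases $c_1(X)$ is neither definite nor zero, and there is no metric. This proves (1).

A K\"ahler--Einstein Fano $n$-fold has $(-K_X)^n\le(n+1)^n$ \cite{Fuj18}. It therefore embeds in $\PP^{2n+1}$, with $\cO(1)=-mK_X$ and with degree at most $k=m^n(n+1)^n$. Being smooth, it is cut out as a scheme by forms of degree $k$.

Let $B$ be the affine space of tuples of $\binom{k+2n+1}{k}$ forms of degree $k$. Use a program which first tests whether the scheme they define is smooth and irreducible of dimension $n$, with $-mK_X\sim\cO(1)$. If not, it answers {\bf rejected}. If so, it determines the type. The proof of Theorem~\ref{family} applies to this program, and gives (2).
\end{proof}

These results treat one variety, one family, or one dimension at a time. They do not decide statements about all dimensions at once. We also leave open the following.

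\medskip
\noindent
{\bf Problem (c):} {\sl Is it decidable whether a polarized manifold over $\Qbar$ has a K\"ahler metric of constant scalar curvature in the class of the polarization?}

\medskip
\noindent
Our argument depends on Theorem~\ref{thm-degen}, which gives every semistable Fano variety a finite witness. We know of no substitute for it for a general polarization.

\appendix
\section{Testing log canonicity in a family}

The subroutine $A_3$ is the usual proof that log canonicity is a constructible condition, carried out explicitly. Let $U$, $B$ and $\Gamma=\sum c_i\Gamma_i$ be its input. We argue by induction on $\dim B$. We may treat the components of $B$ and its singular locus separately, so assume that $B$ is smooth and irreducible.

Find a log resolution $\mu:W\to U\times B$ of $\sum\Gamma_i$. Let $F$ be the simple normal crossing divisor formed by the exceptional locus and the preimages of the $\Gamma_i$. Compute the divisor $\Gamma_W$, supported on $F$, for which
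\[
K_W+\Gamma_W=\mu^*(K_{U\times B}+\Gamma).
\]

For $W$, and for each intersection of components of $F$, compute the locus where the map to $B$ is not smooth. By generic smoothness, the images of these loci are not dense. Remove their closures from $B$. Shrink further so that every component of $F$ which dominates $B$ maps onto the remaining set. This yields a dense open subset $B^\circ\subset B$. Components of $F$ which do not dominate $B$ are absent over $B^\circ$, since smooth maps are open.

For $b\in B^\circ$, the fiber $W_b\to U$ is a log resolution of $\Gamma_b$. The displayed formula restricts to
\[
K_{W_b}+\Gamma_W|_{W_b}=\mu_b^*(K_U+\Gamma_b).
\]
Therefore $(U,\Gamma_b)$ is log canonical if and only if every component of $\Gamma_W$ which dominates $B$ has coefficient at most $1$.

If this condition fails, answer {\bf no}. If it holds, repeat the procedure on $B\setminus B^\circ$, which has smaller dimension. When nothing remains, answer {\bf yes}.

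\end{document}
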